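\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{euscript}
\usepackage[margin=25truemm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\providecommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathscr O}
\newcommand{\Kt}{\mathscr K}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\CH}{\mathrm{CH}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\sirr}{stab.irr}
\DeclareMathOperator{\cg}{cov.gon}

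\title[The stable degree of irrationality]{The stable degree of irrationality of hypersurfaces in Grassmannians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Yoshino proved that a very general hypersurface of degree $d\geq 3+\log_2(n-3)$ in $\Gr(2,n)$, $n\geq5$, is not stably rational.

We determine how far such hypersurfaces are from being stably rational. For all but finitely many triples $(k,n,d)$ with $2\leq k\leq n-2$, a very general complex hypersurface of degree $d$ in $\Gr(k,n)$ has stable degree of irrationality exactly $d$. In particular, a very general quadric section of $\Gr(2,n)$ is not stably rational when $n$ is large.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{A quantitative form of the rationality problem}
We work over $\C$, and degrees refer to the Pl\"ucker embedding. Our starting point is the following result, obtained by the motivic method.

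\begin{proposition}[Yoshino \cite{Y25}]\label{prop:Y}
Let $n\geq4$. Stable irrationality of the very general hypersurface of degree $d$ in $\PP^{2n-5}$ implies the same property in $\Gr(2,n)$. By \cite{S19}, this applies when $n\geq5$ and $d\geq3+\log_2(n-3)$.
\end{proposition}

The \emph{degree of irrationality} $\irr(X)$ of a variety $X$ is the least degree of a dominant rational map $X\dashrightarrow\PP^{\dim X}$. Its stable version (see \cite{B17}) is
\[
\sirr(X)=\min_{m\geq0}\irr(X\times\PP^m).
\]
Thus the conclusion of Proposition \ref{prop:Y} reads $\sirr(X)\geq2$. We replace this inequality by the exact value, allow any Grassmannian, and, for large $n$, remove every condition on $d$.

\begin{theorem}[See Theorem \ref{thm:final}]\label{thm:main}
Let $2\leq k\leq n-2$, and let $X\subset\Gr(k,n)$ be a very general hypersurface of degree $d\geq1$. Assume that
\[
n\geq10^7\qquad\text{or}\qquad d\geq2k(n-k)+2n-6.
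\]
Then $\irr(X\times T)\geq d$ for every variety $T$, and
\[
\sirr(X)=\irr(X)=d.
\]
\end{theorem}

\begin{corollary}
For $n\geq10^7$ and $2\leq k\leq n-2$, a very general hypersurface in $\Gr(k,n)$ is stably rational if and only if it is a hyperplane section.
\end{corollary}

The hypothesis excludes only finitely many triples $(k,n,d)$. Some must be excluded, since general quadric sections of $\Gr(2,4)$ and $\Gr(2,5)$ are rational. We have not optimized the constant $10^7$, and we do not determine the exact list of exceptions. In particular, for small $n$ our theorem does not replace Proposition \ref{prop:Y}.

\subsection{The difficulty of the problem}
There are two obstacles.
\begin{itemize}
\item[1.] Exact values of $\irr$ are usually obtained from canonical forms, and $X$ has none when $d<n$. The usual specialization arguments for stable rationality give only the bound $\sirr(X)\geq2$.
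\item[2.] We degenerate $X$ to a hypersurface with multiplicity $d$ along a subvariety, and we need its generic tangent cone to have no point of degree less than $d$. A diagonal form with distinct squarefree monomial coefficients has this property. However, two general points of $\Gr(2,n)$ lie in a common $\Gr(2,4)$. If both have multiplicity $d$, their tangent cones share a form in four variables. As a result, four blocks of our form cannot be separated by monomial coefficients.
\end{itemize}

\subsection{The contributions of this paper}
The proof has three main parts.
\begin{itemize}
\item[I.] Proposition \ref{prop:criterion} bounds $\sirr$ from below by means of a degeneration. The special fiber is fibered in affine hypersurfaces over a base of large covering gonality. An effective zero-cycle of small degree that moves along rational curves cannot leave the generic fiber of this fibration.
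\item[II.] Proposition \ref{prop:product} shows that certain Schubert classes remain nonzero modulo $d$ in the Chow group of a product of very general hypersurfaces. This handles the four blocks (Proposition \ref{prop:seed}).
\item[III.] Proposition \ref{prop:construction} builds the required degeneration from minors of size at most three.
\end{itemize}

\subsection{Known results for hypersurfaces in Grassmannians}
Let $X\subset\Gr(k,n)$ be very general of degree $d$.
\begin{itemize}
\item $X$ is rational for $(k,n,d)=(2,5,2)$ \cite{DK18}. It is not stably rational for $(k,n,d)=(2,4,3)$ \cite{HT19}.
\item Lange and Zhang \cite{LZ25} show that $X$ has no decomposition of the diagonal if $d\geq4$ and $k(n-k)\leq(d+1)2^{d-4}$.
\item By Hotchkiss \cite{H26} and B\"ohning--von Bothmer--Pirutka--Zhang \cite{BBPZ26}, the hypothesis of Proposition \ref{prop:Y} holds for all $d\geq4$. Hence $\sirr(X)\geq2$ for $k=2$ and $d\geq4$. That hypothesis is false for $d=2$.
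\item Stapleton and Ullery \cite{SU20} prove $\irr(X)=d$ for $d\geq3n-5$, where $X$ is of general type.
\end{itemize}
For hypersurfaces in projective space, see \cite{BDELU17,Ya18} for exact values in large degree and \cite{CS20,F26} for lower bounds on $\irr$ in the Fano range.

\subsection{Outline of the paper}
Section 2 fixes notation. Sections 3 and 4 contain parts I and II. Section 5 treats large degrees. Section 6 contains part III and the proof of the main theorem. Three elementary lemmas are collected in Section 7.

\subsection{Relationship with earlier methods}
Weighted rescaling of normal directions, with products of minors producing monomial coefficients, is used for quartics in \cite[Section 4]{BBPZ26}. Diagonal forms with monomial coefficients are central in Schreieder's work \cite{S19,S21}. Section 4 draws on three classical ideas: Griffiths' use of Lefschetz pencils to detect cycles \cite{G69}, the monodromy argument of Bloch and Esnault for coniveau with finite coefficients \cite{BE96}, and Gabber's use of degenerating elliptic curves \cite[Appendix]{CT02}. Section 5 adapts the arguments of \cite{E88,V96,BCD14,BDELU17,SU20,Ya18} and contains no new method.

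\section{Notation}
\begin{itemize}
\item Varieties are integral. In Sections 3--5 we assume $d\geq2$.
\item We put $N=k(n-k)$ and identify the big cell $\A^N\subset\Gr(k,n)$ with the space of $k\times(n-k)$ matrices $M=(M_{ij})$.
\item $V\subset\C[\A^N]$ is the span of the minors of $M$ of all sizes, including $1$. These minors are the Pl\"ucker coordinates. A polynomial of degree at most $d$ in elements of $V$ is regarded as a section of $\OO(d)$.
\item $\Kt=\bigcup_{l>0}\C((t^{1/l}))$.
\item A form of degree $d$ over a field $L$ is \textbf{$d$-anisotropic} if it has no nontrivial zero over any extension of $L$ of degree less than $d$.
\item $\cg(Z)$ is the least gonality of the curves in a covering family of $Z$. A smooth hypersurface of dimension $m$ and degree $D\geq m+2$ in projective space has $\cg\geq D-m$ \cite[Theorem A]{BDELU17}.
\item Homology and cohomology are singular, with coefficients in $\ZZ/d$ unless stated otherwise. For a closed algebraic subset $W\subset Y$, we write $H^i_W(Y)=H^i(Y,Y\setminus W)$. This group is dual to $H_i(Y,Y\setminus W)$, because $\ZZ/d$ is self-injective.
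\end{itemize}

\section{A lower bound from a degeneration}

\subsection{The criterion}
Throughout this section we fix the following data.
\begin{itemize}
\item $Z$ is a smooth affine variety of positive dimension with $\cg(Z)\geq d$, and $L=\C(Z)$.
\item $q\in\C[Z][y_1,\dots,y_r]$ is a form of degree $d$ that is $d$-anisotropic over $L$ and takes the value $1$ on $L^r$.
\end{itemize}

\begin{proposition}\label{prop:criterion}
Let $\cU$ be an affine scheme of finite type over $\C[[t]]$ with special fiber $\cU_0=\{q=1\}\subset Z\times\A^r$. Assume that $\cU$ is smooth over $\C[[t]]$ along $\cU_0$, and that $\cU_\Kt$ is integral. Then $\irr(\cU_\Kt\times T)\geq d$ for every $\Kt$-variety $T$.
\end{proposition}

\begin{proof}
Let $\cX$ be a projective closure of $\cU$, and let $e<d$. View the generic point of $Z$ as a point $\eta\in Z(L)$. The fiber of $(\cU_0)_L\to Z_L$ over $\eta$ is $Q=\{q=1\}\subset\A^r_L$.

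Step 1. Consider a morphism $\PP^1_L\to\Sym^e(\cX_0)_L$. We claim that if the cycle attached to one $L$-point meets $Q$, then so does the cycle attached to every $L$-point.

Normalize the components of the family of cycles. This gives integral curves $C_i$, finite of degree at most $e$ over $\PP^1_L$, and morphisms $g_i\colon C_i\to(\cX_0)_L$. The support of each cycle is the union of the images of the corresponding fibers. Suppose that $g_i(C_i)$ meets $Q$. Since $\cU_0$ is open in $\cX_0$, we obtain a rational map $C_i\dashrightarrow Z_L$ that takes the value $\eta$. If it were nonconstant, a curve of gonality at most $e$ would pass through the geometric generic point of $Z$. That curve would spread out to a covering family, contrary to $\cg(Z)\geq d$. So $g_i$ maps a dense open subset of $C_i$ into $Q$.

This map extends to a morphism from $C_i$ to the closure $\overline Q\subset\PP^r_L$. A point of $C_i$ above an $L$-point of $\PP^1_L$ has degree at most $e$, so it cannot map to $\overline Q\setminus Q=\{q=0\}$. It therefore maps to $Q$, where the extension agrees with $g_i$ by separatedness. The claim follows.

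Step 2. Suppose that $\phi\colon\cU_\Kt\times T\dashrightarrow\PP^l_\Kt$ is dominant of degree $e$. Choose dense open subsets $O'$ of the source and $O$ of the target such that $O'\to O$ is finite \'etale, and choose a point $(x',\tau)\in O'$. After replacing $t$ by a root, we may assume that all of this is defined over $\C((t))$. Projecting the fibers of $\phi$ to the first factor gives a morphism $\Phi\colon O\to\Sym^e\cX$.

Take $x_0\in Q(L)$. By smoothness and Hensel's lemma, its lifts to $\cU(L[[t]])$ are Zariski dense in $\cU_{L((t))}$. Choose a lift $x$ with $(x,\tau)\in O'$. A line through $\phi(x,\tau)$ and $\phi(x',\tau)$ gives a morphism $\PP^1_{L((t))}\to\Sym^e\cX$ that joins their images under $\Phi$. By Lemma \ref{lem:R}, the reductions of these two cycles are joined by a chain of morphisms $\PP^1_L\to\Sym^e(\cX_0)_L$.

The first reduction contains $x_0$, so by Step 1 the second also meets $Q$. But the second consists of $\C$-points, and these do not lie over $\eta$. This is a contradiction.
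\end{proof}

\subsection{Constructing the model}

\begin{definition}
A \textbf{weighted presentation} of a closed embedding $Z\subset\A^N$ consists of equations $f_1,\dots,f_r$ of $Z$, with independent differentials along $Z$, and positive integers $a_1,\dots,a_r$. Suppose that, for some $a$ and some polynomials $\chi_i$,
\begin{equation}\label{eq:limit}
\sum_{a_i=a}\chi_if_i\in V+(f_j\mid a_j>a).
\end{equation}
Then we call $\sum_{a_i=a}\chi_i|_Z\,y_i$ a \textbf{limit form}. A function $\chi$ on $Z$ is a \textbf{multiplier} of $f_i$ if $\chi y_i$ is a limit form.
\end{definition}

\begin{proposition}\label{prop:model}
Suppose that, for some weighted presentation of $Z\subset\A^N$, the form $q$ is a $\C$-linear combination of products of $d$ limit forms. Then a very general hypersurface $X\subset\Gr(k,n)$ of degree $d$ satisfies $\irr(X\times T)\geq d$ for every variety $T$.
\end{proposition}

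\begin{proof}
The scheme
\[
\mathcal A=\{f_i=t^{a_i}y_i\ (1\leq i\leq r)\}\subset(\A^N\times\A^r)_{\C[[t]]}
\]
is smooth over $\C[[t]]$. Its generic fiber is $\A^N$ and its special fiber is $Z\times\A^r$. If $\ell\in V$ is the element appearing in \eqref{eq:limit}, then $t^{-a}\ell$ is regular on $\mathcal A$ and reduces to the corresponding limit form. Hence there is a form $\tilde q$ of degree $d$ in the Pl\"ucker coordinates that is regular on $\mathcal A$ and reduces to $q$. Its coefficients lie in $k_0[t^{-1}]$ for some finitely generated field $k_0\subset\C$.

Let $F_1$ be a form of degree $d$ whose complex coefficients are algebraically independent over $k_0$, and put $F=\tilde q-1+tF_1$. The coefficients of $F$ are algebraically independent over $\Q$. In particular, $F$ defines an integral hypersurface over $\Kt$. By Euler's formula $\{q=1\}$ is smooth, so Proposition \ref{prop:criterion} applies to $\cU=\{F=0\}\subset\mathcal A$.

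Finally, every complex form of degree $d$ with algebraically independent coefficients is the image of $F$ under a field isomorphism $\Kt\to\C$. The conclusion therefore holds for all such forms.
\end{proof}

\section{Cycles on products of very general hypersurfaces}
This section uses the following notation.
\begin{itemize}
\item $G=\Gr(2,c+2)$, so $\dim G=2c$.
\item $X_s$ is the hypersurface given by $s\in|\OO_G(d)|$, and $\cX_S\to S$ is the universal family over a subset $S$ of this linear system.
\item $\sigma_\alpha$ runs over the Schubert classes of $G$, and $|\alpha|$ is the codimension of $\sigma_\alpha$.
\end{itemize}
We use the following facts from Lefschetz theory \cite[Chapters 1--3]{V03}. Let $X$ be a smooth member. Restriction $H^i(G)\to H^i(X)$ is bijective for $i<2c-1$. Since $G$ has no odd homology and no torsion, $H_{2c-1}(X,\ZZ)$ is free and is generated by the vanishing cycles of any Lefschetz pencil. These cycles are conjugate up to sign under the monodromy of the pencil. Up to homotopy, a singular member of the pencil is obtained from $X$ by attaching a $2c$-cell along a vanishing cycle.

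\subsection{A vanishing statement}

\begin{proposition}\label{prop:vanishing}
Let $j\geq1$ and $c\geq6j+2$, and let $U\subset|\OO_G(d)|$ be a dense Zariski open set of smooth members. There is a linear subsystem $S$ of dimension at most $5$, containing a Lefschetz pencil that meets $U$, with the following properties.
\begin{itemize}
\item[(a)] The vanishing cycles of the pencil are primitive in $H_{2c-1}(X,\ZZ)$.
\item[(b)] Let $Y$ be a smooth projective variety, $W\subset Y$ a closed subset, and $B\in H_{2b}(Y,Y\setminus W)$. Let $\cW'\subset W\times\cX_{S\cap U}$ be a closed subset whose fibers $W'_s$ have codimension at least $b+c-j$ in $Y\times X_s$. Assume that the pair $(Y\times\cX_{S\cap U},\cW')$ is topologically locally trivial over $S\cap U$. Then the slant product
\[
H^{2b+2c-1}_{W'_s}(Y\times X_s)\longrightarrow H^{2c-1}(X_s),\qquad\theta\longmapsto\theta/B,
\]
is zero for every $s\in S\cap U$.
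\end{itemize}
\end{proposition}

\begin{proof}
Step 1. We construct a degeneration. Put $m=2j$. In the $2\times c$ matrix of the big cell of $G$, choose $m$ blocks of size $2\times3$ and one of size $2\times2$, with disjoint columns. On each $2\times3$ block, with entries $m_{ab}$ and minors $\Delta_{ab}$, impose
\[
m_{13}=m_{23}-m_{11}=m_{21}-m_{12}=m_{22}-\Delta_{13}=\Delta_{12}+m_{22}-\tau=0.
\]
These equations define the affine cubic $E_\tau=\{m_{12}^2=m_{11}^3+m_{11}^2-\tau\}$, which is nodal for $\tau=0$. Require the $2\times2$ block to be a scalar matrix $xI$, and all remaining entries to vanish.

We obtain $r=2c-m-1$ equations $\ell_i(\tau)$ that cut out $\A^1\times E_\tau^m$. They are linear in the Pl\"ucker coordinates and have degree at most one in $\tau$. The $2\times2$ block also gives a quadratic expression $F_0$ in the Pl\"ucker coordinates that restricts to $x^3-1$.

Choose $F_1\in U$ and a Lefschetz pencil through $F_1$. Let $S$ be spanned by this pencil, by $F_0$, and by the three coefficients of $\sum\ell_i(\tau)^2$ as a polynomial in $\tau$. Then $\dim S\leq5$. For $\lambda=(t,\tau,u)\in\A^3$ put
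\[
\cU_\lambda=\Bigl\{\ell_i(\tau)=ty_i\ (1\leq i\leq r),\quad\sum y_i^2=F_0+uF_1\Bigr\}\subset\A^{2c}\times\A^r.
\]
For $t\neq0$, this is the affine part of the member $s(\lambda)=\sum\ell_i(\tau)^2-t^2F_0-t^2uF_1$ of $S$. The Zariski open set $\Omega=\{t\neq0,\ s(\lambda)\in U\}$ is nonempty, as one sees by letting $u\to\infty$. Moreover,
\[
\cU_{(0,\tau,0)}=A\times E_\tau^m,\qquad A=\Bigl\{\sum y_i^2=x^3-1\Bigr\}.
\]
The family is smooth at the smooth points of these fibers. Compact subsets of their smooth loci can therefore be transported to all nearby fibers.

Step 2. We prove (a). The variety $A$ is the Milnor fiber of an $A_2$ singularity, so it contains two $r$-spheres $\rho,\rho'$ with intersection number $\pm1$. Let $E$ be the smooth locus of $E_0$. Let $o$ be one of the two points above the node in the normalization, and let $\epsilon\subset E$ be a small loop around $o$. Transporting $\rho\times\epsilon^m$ gives a class $\gamma_\lambda\in H_{2c-1}(\cU_\lambda,\ZZ)$ for $\lambda$ in a small ball around $0$.

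For small $\tau\neq0$, the loop $\epsilon$ becomes a nonseparating loop on $E_\tau$, and some loop $\epsilon'$ meets it once. Hence $\gamma_{(0,\tau,0)}$ has intersection number $\pm1$ with the compact cycle $\rho'\times(\epsilon')^m$. This persists at nearby points of $\Omega$. The intersection of $\Omega$ with the ball is connected. So, for all small $\lambda\in\Omega$, the image of $\gamma_\lambda$ in $H_{2c-1}(X_{s(\lambda)},\ZZ)$ has intersection number $1$ with some class.

In particular, this free group is nonzero. The vanishing cycles generate it and are conjugate up to sign, so none of them is divisible by a prime.

Step 3. In the situation of (b), we show that $\langle\theta/B,\gamma_\lambda\rangle=0$ for some small $\lambda\in\Omega$ and all $\theta$.

Take a line through $0\in\A^3$ that meets $\Omega$. Form the closure of the family $W'_{s(\lambda)}\cap(Y\times\cU_\lambda)$ along this line, and let $W_m$ be its intersection with $Y\times A\times E^m\subset Y\times\cU_0$. For $i=m,\dots,1$, let $W_{i-1}$ be the fiber over $o$ of the closure of $W_i$ in $Y\times A\times E^{i-1}\times(E\cup\{o\})$. Each of these operations is a specialization over a curve. Hence $W_i$ has codimension at least $b+c-j$ in $Y\times A\times E^i$. It is contained in $W\times A\times E^i$.

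The class $B\times\rho$ of the pair $(Y\times A,(Y\setminus W)\times A)$ has degree
\[
2b+r=2(b+c-j)-1.
\]
This is less than the real codimension of $W_0$, so the homology of the pair $(Y\times A,(Y\times A)\setminus W_0)$ vanishes in this degree. By the exact sequence of a triple, $B\times\rho$ is represented by a compact relative cycle $\Theta$ disjoint from $W_0$.

If a compact set misses $W_{i-1}$, then its product with a sufficiently small loop around $o$ misses $W_i$. Choosing the loops one after another, we find that $\Theta\times\epsilon_1\times\dots\times\epsilon_m$ misses $W_m$. Transport this cycle along our line, using the identity on $Y$. For small $\lambda\neq0$ we obtain a representative of $B\times\gamma_\lambda$ that misses $W'_{s(\lambda)}$. It pairs to zero with every $\theta$ supported on that set.

Step 4. The images of the slant products form a local subsystem $I$ of $H^{2c-1}(X_s)$ on the connected variety $S\cap U$. By Steps 2 and 3, every $I_s$ annihilates an integral class $\gamma$ that has intersection number $1$ with some class.

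Identify homology and cohomology by Poincar\'e duality. Let $\xi\in I_s$, let $\delta$ be a vanishing cycle, and put $a=\langle\xi,\delta\rangle\in\ZZ/d$. The Picard--Lefschetz formula gives $a\delta\in I_s$. Since the conjugates of $\delta$ generate, $aH^{2c-1}(X_s)\subset I_s$. Pairing with $\gamma$ gives $a=0$. Thus $\xi$ annihilates all vanishing cycles, and $\xi=0$.
\end{proof}

\subsection{Exterior products with Schubert classes}

\begin{definition}
Let $j\geq1$. A cycle $z$ of codimension $b$ on a smooth projective variety $Y$ is \textbf{$j$-trivial} if its class vanishes in $H^{2b}_W(Y)$ for some closed set $W$ of codimension at least $b-j$ containing the support of $z$.
\end{definition}

This is the usual coniveau condition on cycles. It depends only on the class of $z$ in $\CH^b(Y)/d$, and the zero class is $1$-trivial. When $Y$ is a point and $b=0$, it says that the integer $z$ is divisible by $d$.

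\begin{proposition}\label{prop:product}
Let $c\geq6j+2$, let $Y$ be a smooth projective variety, and let $z_\alpha\in\CH^{b+c-|\alpha|}(Y)$. Assume that some $z_\alpha$ with $|\alpha|=c$ is not $(j+c+4)$-trivial. Then, for very general $s$, the cycle $\sum_\alpha z_\alpha\times\sigma_\alpha|_{X_s}$ on $Y\times X_s$ is not $j$-trivial.
\end{proposition}

\begin{proof}
We omit the class of a point of $G$, which restricts to zero. Represent each $z_\alpha$ by a cycle and each $\sigma_\alpha$ by a Schubert variety. Let $\zeta$ be the cohomology class with supports of $\sum z_\alpha\times\sigma_\alpha$. We use the same letter for its pullbacks.

Step 1. Suppose that the set of $s$ for which the cycle is $j$-trivial lies in no countable union of proper closed subsets. Hilbert schemes have countably many components, and algebraic families of pairs are generically topologically locally trivial \cite{Ve76}. So the closed sets that witness $j$-triviality are parametrized by countably many varieties. One of these dominates $|\OO_G(d)|$. Cut it down to a generically finite cover, and take the union of the closed sets in each fiber.

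We obtain a dense open set $U$ of smooth members and a closed set $\cW'\subset Y\times\cX_U$ containing the support of $\zeta$. After shrinking $U$, the pair is locally trivial over $U$, each $W'_s$ has codimension at least $b+c-j$, and
\[
\zeta=0\quad\text{in }H^{2b+2c}_{W'_s}(Y\times X_s)\qquad(s\in U).
\]
Take $S$ as in Proposition \ref{prop:vanishing}, and let $W\subset Y$ be the closure of the image of $\cW'|_{S\cap U}$. Then $W$ contains the supports of the $z_\alpha$, and
\[
\dim W\leq(\dim Y+2c-1)-(b+c-j)+5=\dim Y-b+(j+c+4).
\]
It suffices to prove that $\langle z_\alpha,B\rangle=0$ whenever $|\alpha|=c$ and $B\in H_{2b}(Y,Y\setminus W)$, since this contradicts the hypothesis.

Step 2. Let $C\subset S$ be the Lefschetz pencil, and let $C^\circ\subset C\cap U$ be a dense affine open subset. Cover $C^\circ$ by two classical open sets such that all components of these sets and of their intersection are contractible. The class $\zeta\in H^{2b+2c}_{\cW'}(Y\times\cX_{C^\circ})$ vanishes over both sets. It is therefore a Mayer--Vietoris boundary of classes in groups $H^{2b+2c-1}_{W'_s}(Y\times X_s)$. The slant product with $B$ commutes with this boundary up to sign. By Proposition \ref{prop:vanishing}(b), $\zeta/B=0$. In other words, the class
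\[
\sigma=\sum_{|\alpha|=c}\langle z_\alpha,B\rangle\,\sigma_\alpha\in H^{2c}(G)
\]
pulls back to zero on $\cX_{C^\circ}$.

Step 3. We show that $\sigma=0$. The map $\pi\colon\cX_C\to G$ is a blow-up with smooth center. By Step 2, the Poincar\'e dual of $\pi^*\sigma$ comes from the groups $H_{2c}(X_s)$ with $s\in C\setminus C^\circ$. Since $\pi_*\pi^*\sigma=\sigma$, it is enough to see that these groups map to zero in $H_{2c}(G)$.

If $X_s$ is smooth, then $H_{2c}(X_s)\cong H^{2c-2}(X_s)\cong H^{2c-2}(G)$. The map is multiplication by $[X_s]=d\,c_1(\OO(1))$, which is zero modulo $d$. If $X_s$ is singular, with nearby smooth member $X$ and vanishing cycle $\delta$, there is an exact sequence
\[
H_{2c}(X)\longrightarrow H_{2c}(X_s)\longrightarrow\ZZ/d\xrightarrow{\ \delta\ }H_{2c-1}(X).
\]
The last map is injective by Proposition \ref{prop:vanishing}(a). So the first is surjective, and we are reduced to the smooth case.
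\end{proof}

\subsection{A form with four blocks}
Put $(c_1,c_2,c_3)=(633,87,9)$ and $G_i=\Gr(2,c_i+2)$. Let $w_i$ be a tuple of $c_i$ variables, and let $\mathbf y_i$ be a tuple of $c_i+1$ variables.

\begin{proposition}\label{prop:seed}
There are forms $\Psi_i$ of degree $d$ in the Pl\"ucker coordinates of $G_i$ such that
\begin{equation}\label{eq:seed}
y_0^d+\sum_{i=1}^3\Psi_i\bigl((1,w_i,0)\wedge(0,\mathbf y_i)\bigr)
\end{equation}
is $d$-anisotropic over $\C(w_1,w_2,w_3)$.
\end{proposition}

\begin{proof}
Let $\Pi_i\subset\PP^{c_i+1}$ be the last coordinate hyperplane, and let $G_i'\cong\Gr(2,c_i+1)$ be the variety of lines in $\Pi_i$. Put
\[
P_i=\{(p,\ell)\in\Pi_i\times G_i\mid p\in\ell\},\qquad P=P_1\times P_2\times P_3.
\]
Then $P_i$ is a $\PP^{c_i}$-bundle over $\Pi_i$, with generic fiber the projective space of the $\mathbf y_i$. It is also the blow-up of $G_i$ along the codimension two subvariety $G_i'$. Let $X_i$, $X_i'$ and $\widetilde X_i$ be the zero loci of $\Psi_i$ in $G_i$, $G_i'$ and $P_i$. For general $\Psi_i$ they are smooth, and $\widetilde X_i$ is the blow-up of $X_i$ along $X_i'$.

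For a class on a product of the cellular varieties $G_i$, $G_i'$, $P_i$, we call \emph{middle part} its K\"unneth component of middle codimension in every factor.

Step 1. We choose the $\Psi_i$ so that the following holds. If $\gamma\in\CH^{c_1+c_2+c_3}(P)$ restricts to a multiple of $d$ on $\widetilde X_1\times\widetilde X_2\times\widetilde X_3$, then the middle part of $\gamma$ is divisible by $d$.

The blow-up formulas for $P_i$ and $\widetilde X_i$ are compatible with restriction. So it suffices to prove the same assertion for the eight products in which each pair $\widetilde X_i\subset P_i$ is replaced by $X_i\subset G_i$ or by $X_i'\subset G_i'$.

Consider a class of middle codimension on such a product, and suppose that a Schubert coefficient of its middle part is not divisible by $d$. Start with $Y$ a point, and apply Proposition \ref{prop:product} three times, adding the factors in the order $1,2,3$ and taking $j=105,14,1$. This is allowed because
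\[
c_1-1=6\cdot105+2,\qquad c_2-1=6\cdot14+2,\qquad c_3-1=6\cdot1+2,
\]
\[
14+c_2+4=105,\qquad1+c_3+4=14.
\]
The restricted class is then not $1$-trivial, so it is not divisible by $d$. There are only countably many classes to consider. Hence successive very general choices of $\Psi_1,\Psi_2,\Psi_3$ work for all of them.

Step 2. Let $(y_0,\mathbf y_1,\mathbf y_2,\mathbf y_3)$ be a nontrivial zero of \eqref{eq:seed} over an extension $L'$ of degree $e$. The vectors $\mathbf y_i$ define an $L'$-point of $P$; if $\mathbf y_i=0$, we use any point of the generic fiber of $P_i\to\Pi_i$. Choose a normal projective model $\Gamma_0$ of $L'$ on which this point extends to a morphism $\phi\colon\Gamma_0\to P$.

The class $\gamma=\phi_*[\Gamma_0]$ has degree $e$ over $\Pi_1\times\Pi_2\times\Pi_3$, and this degree depends only on its middle part. Let $D_i\subset P$ be the preimage of $\widetilde X_i$. We will show that $D_1D_2D_3\cdot\gamma$ is divisible by $d$ in $\CH(D_1\cap D_2\cap D_3)$. Step 1 then gives $d\mid e$, which proves the proposition.

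Step 3. Intersect with $D_1,D_2,D_3$ in turn, normalizing at each stage. Each $\OO(D_i)$ is a $d$-th power, and intersections with divisors commute. So a component contained in a divisor that has not yet been used contributes a multiple of $d$, and we discard it. In particular, we may assume that $\phi(\Gamma_0)$ lies in no $D_i$.

What remains is a sum of terms $m_1m_2m_3\,\phi_*[\Gamma_3]$, indexed by chains $\Gamma_0,\Gamma_1,\Gamma_2,\Gamma_3$. Here $\Gamma_i$ is the normalization of a prime divisor of $\Gamma_{i-1}$. It maps into $D_i$ but not into $D_{i'}$ for $i'>i$, and $m_i$ is the order along it of the pullback of $D_i$.

Such a chain defines a valuation $v\colon(L')^*\to\ZZ^3$. Let $f_i$ be a local equation of $D_i$ at the center of $v$. The matrix with rows $v(f_1),v(f_2),v(f_3)$ is triangular with diagonal $m_1,m_2,m_3$. Each of the four terms of \eqref{eq:seed} is either zero or has value congruent modulo $d\ZZ^3$ to $0$, $v(f_1)$, $v(f_2)$, $v(f_3)$, respectively. The terms are not all zero and their sum is zero, so two nonzero terms have the same value. Hence the determinant $m_1m_2m_3$ is divisible by $d$.
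\end{proof}

\section{Hypersurfaces of large degree}
In this section $G=\Gr(k,n)$ with $2\leq k\leq n-2$, and $H$ is the Pl\"ucker class. We need the following form of the Cayley--Bacharach lemma \cite[Lemma 2.4]{BCD14}. Suppose that $e$ distinct points of a projective space have the property that every form of degree $p\geq1$ vanishing at all but one of them vanishes at all of them. Then $e\geq p+2$, and the points are collinear if $e\leq2p+1$.

\begin{proposition}\label{prop:large}
Let $d\geq2N+2n-6$, put $p=d-N-n+2$, and let $X\subset G$ be very general of degree $d$.
\begin{itemize}
\item[(a)] If $C$ is the normalization of a curve in $X$, then $K_C-pH$ is effective.
\item[(b)] Let $C'\subset X\times\PP^1$ be an integral curve of degree $e\geq1$ over $\PP^1$ that is not contracted in $X$. Then $e\geq p+2$. If $e<d$, its general fiber over $\PP^1$ is collinear.
\item[(c)] $\irr(X\times T)\geq d$ for every variety $T$.
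\end{itemize}
\end{proposition}

\begin{proof}
(a) Let $\cX\subset G\times H^0(G,\OO(d))$ be the universal hypersurface. The action of $\mathrm{GL}_n$ gives vector fields on $\cX$ that generate the quotient $T_G$ of $T_\cX$. At a point of $G$, the kernel consists of the forms vanishing there. After twisting by $H$, this kernel is generated by the sections $\ell'F\otimes\ell-\ell F\otimes\ell'$, with $\ell,\ell'$ linear and $\deg F=d-1$. So $T_\cX(H)|_X$ is globally generated.

As $X$ is very general, $C\to X$ extends to a family over an \'etale neighborhood of $[X]$. Its normal sheaf $\mathcal N$, of rank $N-2$, is therefore a quotient of $T_\cX|_C$. Since $K_X=(d-n)H$, the divisor class
\[
\det(\mathcal N(H))=K_C-(d-n)H+(N-2)H=K_C-pH
\]
is effective.

(b) Let $\omega$ be a nonzero section from (a), for the image of $C'$ in $X$. For every form $F$ of degree $p$, the pullback of $F\omega$ is a regular one-form on the normalization of $C'$. Its trace to $\PP^1$ is zero. Thus a general fiber has the Cayley--Bacharach property in degree $p$. Both claims follow, because $d-1\leq2p+1$.

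(c) Suppose that $X\times T\dashrightarrow\PP^l$ is dominant of degree less than $d$. For general $u\in\PP^l$, let $\Gamma_u\subset X$ be the image of the fiber, taken as a reduced set, and let $e<d$ be its cardinality. The preimage of a general line in $\PP^l$ is irreducible and is not contracted in $X$. By (b), $e\geq p+2\geq3$ and $\Gamma_u$ spans a line $\ell_u$. This line lies in $G$, which is cut out by quadrics. It does not lie in $X$, by (a).

The residual cycle $\ell_u\cdot X-\Gamma_u$ is effective of degree $d-e$, and
\[
1\leq d-e\leq N+n-4<p+2.
\]
By (b) it is constant along general lines of $\PP^l$, hence constant. So all the lines $\ell_u$ pass through one point $o$. Then $X$ lies in the embedded tangent space of $G$ at $o$, and hence in a hyperplane. This is impossible for $d\geq2$.
\end{proof}

\section{Application: Hypersurfaces in large Grassmannians}
By duality we may assume $k\leq n/2$. Let $n\geq10^7$ and $d\geq2$. We fix the following notation.
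\begin{itemize}
\item $g=\lfloor\sqrt n/4\rfloor$, $h=\lceil2\log_2n\rceil$, and $D=2^h$.
\item The \emph{primary variables} are the $729$ entries $w$ of the tuples $w_1,w_2,w_3$ of Proposition \ref{prop:seed}, a partner $\bar w$ for each of them, and
\[
\kappa_1,\kappa_2,\kappa_3,\qquad\mu_1,\dots,\mu_g,\qquad\nu_1,\dots,\nu_g,\qquad\omega.
\]
Their number is $2g+1462\leq4g$. We put $\mu_0=\nu_0=1$.
\item $Z$ is the affine Fermat hypersurface
\[
\sum(w^D-\bar w^D)+\sum\kappa_i^D+\sum\mu_a^D+\sum\nu_a^D+\omega^D=1.
\]
\item A \emph{monomial of type $(a,b)$} is a product of $a$ distinct variables among $\mu_1,\dots,\mu_g$ and $b$ distinct variables among $\nu_1,\dots,\nu_g$.
\end{itemize}
Lemma \ref{lem:numbers} guarantees that there is room for all the choices made below.

We first embed $Z$ in a larger affine space by adding coordinates. Its equations are the following, in this order.
\begin{itemize}
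\item[(E1)] $\pi_{ab}-\mu_a\nu_b$ for $1\leq a,b\leq g$, ordered lexicographically.
\item[(E2)] For each primary variable $\xi=\xi_0$ and for $p=0,\dots,h-1$, the three equations
\[
\xi_p'-\mu_a\xi_p,\qquad\xi_p''-\mu_b\xi_p,\qquad\xi_{p+1}-\xi_p^2.
\]
Here $\{a,b\}$ is a two-element subset of $\{1,\dots,g\}$, chosen differently for each pair $(\xi,p)$.
\item[(E3)] The Fermat equation, written as a linear equation in the coordinates $\xi_h$.
\end{itemize}

Let $x_1,\dots,x_s$ be all the coordinates. We have $3s\leq n-k$. Embed $\A^s$ linearly in $\A^N$ as follows. For $i\leq\min(k,3)$, row $i$ carries $(x_1,\dots,x_s)$ in columns $(i-1)s+1,\dots,is$, and all other entries are zero. We identify $x_a$ with $M_{1,a}$. This subspace has the following equations, in this order.
\begin{itemize}
\item[(L1)] Three groups, indexed by $i=1,2,3$:
\[
e_{1,a}=M_{1,s+a},\qquad e_{2,a}=M_{2,a},\qquad e_{3,a}=M_{2,s+a}-M_{1,a}\qquad(1\leq a\leq s).
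\]
Group $i$ begins with the $c_i+1$ equations for which $x_a$ is an entry of $(w_i,\kappa_i)$; we call them its \emph{head}. Next come the equations for which $x_a$ is one of the coordinates $\pi$, and then the rest.
\item[(L2)] The equations for the other entries of the first $\min(k,3)$ rows, row by row. They have the form $M_{ij}$ or $M_{3,2s+a}-M_{1,a}$.
\item[(L3)] The entries $M_{ij}$ with $i\geq4$.
\end{itemize}

List all the equations in the order (L1), (L2), (L3), (E1), (E2), (E3). Give them strictly decreasing positive weights, except that the equations within one head share a weight. Every equation other than (E3) eliminates one variable, so this is a weighted presentation of $Z\subset\A^N$.

Let $\mathbf y_i$ be the tuple of variables attached to the head of group $i$, and let $y_0$ be the variable attached to $\pi_{11}-\mu_1\nu_1$.

\begin{proposition}\label{prop:construction}
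This presentation has the following properties.
\begin{itemize}
\item[(a)] The Pl\"ucker coordinates of $(1,w_i,\kappa_i)\wedge(0,\mathbf y_i)$ are limit forms.
\item[(b)] Every equation $f$ outside the heads has the multiplier $1$. One can attach to each such $f$ a product $\chi_f$ of two of its multipliers, in such a way that the $\chi_f$ are distinct squarefree monomials in $\kappa,\mu,\nu$, and $\chi_f=1$ for $f=\pi_{11}-\mu_1\nu_1$.
\item[(c)] With $\Psi_i$ as in Proposition \ref{prop:seed}, the form
\[
q=y_0^d+\sum_{i=1}^3\Psi_i\bigl((1,w_i,\kappa_i)\wedge(0,\mathbf y_i)\bigr)+\sum_{\chi_f\neq1}\chi_f\,y_f^d
\]
is a linear combination of products of $d$ limit forms, and it is $d$-anisotropic over $\C(Z)$.
\end{itemize}
\end{proposition}

\begin{proof}
(a) Each $e_{i,a}$ lies in $V$. The expressions
\[
M_{2,s+a}\,e_{1,b}-M_{2,s+b}\,e_{1,a},\qquad M_{1,a}\,e_{2,b}-M_{1,b}\,e_{2,a}
\]
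are minors up to sign. Modulo the first group, $M_{1,a}M_{2,s+b}$ is also a minor. Hence, modulo the first group, $V$ contains
\[
M_{1,a}\,e_{3,b}-M_{1,b}\,e_{3,a}=M_{1,a}M_{2,s+b}-M_{1,b}M_{2,s+a}.
\]
In all three expressions the two coefficients restrict to $x_a$ and $x_b$ on $Z$. Taking $a$ and $b$ in the head gives (a).

(b) The linear equations lie in $V$. By the computation in (a), every polynomial of degree at most two in $x$ lies in $V$ modulo (L1). So $1$ is a multiplier of every equation. We find further multipliers as follows.
\begin{itemize}
\item The three expressions in (a) show that an equation $e_{i,b}$ outside the head has the multiplier $x_a$ whenever $e_{i,a}$ precedes it.
\item The equations (L2) and (E3) have every $x_a$ as a multiplier. For $M_{1,j}$, use the minor with rows $1,2$ and columns $s+a,j$. For an entry $M_{ij}$ with $i=2,3$, choose a row $i'<i$ whose entry in column $j$ vanishes modulo earlier equations. Take the minor with rows $i',i$, with column $j$, and with the column in which row $i'$ carries $x_a$. It is congruent to $\pm x_aM_{ij}$. The remaining terms that occur have degree at most two in $x$.
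\item The equations (L3) have every $x_ax_b$ as a multiplier. Indeed, two of the first three rows vanish in column $j$ modulo (L1) and (L2). Together with row $i$, they give a $3\times3$ minor congruent to $\pm x_ax_bM_{ij}$.
\item If an equation $x_e-x_ax_b$ precedes $x_{e'}-x_ax_{b'}$, then the latter has the multiplier $x_b$, because
\[
x_b(x_{e'}-x_ax_{b'})\equiv x_bx_{e'}-x_ex_{b'}.
\]
So $\pi_{ab}-\mu_a\nu_b$ has the multipliers $\mu_{a-1}$ and $\nu_{b-1}$. The first two equations of a triple in (E2) have all the $\nu$'s as multipliers, and the third has $\mu_a$ and $\mu_b$.
\end{itemize}
Write $\pi^{(1)},\pi^{(2)},\dots$ for the coordinates $\pi_{ab}$ in the order used in (L1), and put $\pi^{(0)}=1$. We assign the monomials according to the following table, never using one twice.
\begin{center}
\begin{tabular}{l|l}
equation $f$ & $\chi_f$\\ \hline
$\pi_{ab}-\mu_a\nu_b$ & $\mu_{a-1}\nu_{b-1}$\\
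first two equations of a triple in (E2) & type $(0,2)$\\
third equation of a triple in (E2) & $\mu_a\mu_b$\\
equation of group $i$ belonging to $\pi^{(l)}$ & $\kappa_i\pi^{(l-1)}$\\
later equations of each group, (L2), (E3) & type $(2,2)$\\
(L3) & type $(4,4)$
\end{tabular}
\end{center}
On $Z$, a monomial of type $(2,2)$ is a product of two coordinates $\pi$, and one of type $(4,4)$ is a product of four. So each $\chi_f$ is a product of two multipliers of $f$. The second, fifth and sixth lines require at most $8gh$, $3n$ and $n^2$ monomials, respectively. These exist by Lemma \ref{lem:numbers}.

(c) If $\chi_f=\chi'\chi''$ as in (b), then $\chi_fy_f^d=(\chi'y_f)(\chi''y_f)y_f^{d-2}$. Together with (a), this gives the first claim.

Solving the Fermat equation for $\omega$ near $1$ embeds $\C(Z)$ in the fraction field of
\[
\C(w_1,w_2,w_3)[[\bar w-w,\kappa,\mu,\nu]].
\]
The lexicographic order gives a valuation on $\C(Z)$ with residue field $\C(w_1,w_2,w_3)$. Its value group is free on the values of the formal variables. The first four terms of $q$ reduce to the form \eqref{eq:seed}. A ratio of two distinct squarefree monomials has primitive value. The second claim now follows from Proposition \ref{prop:seed} and Lemma \ref{lem:valuation}.
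\end{proof}

\begin{theorem}\label{thm:final}
Let $2\leq k\leq n-2$, and assume $n\geq10^7$ or $d\geq2N+2n-6$. A very general hypersurface $X\subset\Gr(k,n)$ of degree $d\geq1$ satisfies $\irr(X\times T)\geq d$ for every variety $T$, and $\sirr(X)=\irr(X)=d$.
\end{theorem}

\begin{proof}
Every minor has degree at most one in $M_{1,1}$. Forgetting this entry gives a map $X\dashrightarrow\A^{N-1}$ of degree $d$. So $\sirr(X)\leq\irr(X)\leq d$, and it remains to prove the lower bound for $d\geq2$.

If $d\geq2N+2n-6$, the lower bound is Proposition \ref{prop:large}(c). Otherwise $n\geq10^7$, and the Fermat hypersurface $Z$ satisfies
\[
\cg(Z)\geq D-4g\geq n^2-n\geq2N+2n>d.
\]
The form $q$ of Proposition \ref{prop:construction}(c) takes the value $1$ when $y_0=1$ and all other variables vanish. Thus $Z$ and $q$ satisfy the hypotheses of Section 3, and Proposition \ref{prop:model} applies.
\end{proof}

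\section{Appendix}

\subsection{A lemma on rational curves}
The following is the well-known specialization of $R$-equivalence; see \cite{K04}.

\begin{lemma}\label{lem:R}
Let $\mathcal Y$ be projective over $L[[t]]$. Suppose that two $L((t))$-points are images of rational points under a morphism $\PP^1_{L((t))}\to\mathcal Y$. Then their reductions are joined by a chain of morphisms $\PP^1_L\to\mathcal Y_0$, linked at $L$-points.
\end{lemma}

\begin{proof}
Resolve the map $\PP^1_{L[[t]]}\dashrightarrow\mathcal Y$ by blowing up closed points. Before any blow-up, the two sections meet the special fiber $\PP^1_L$ in $L$-points. Each blow-up preserves the existence of a chain between them. Indeed, the old curves lift, and an $L$-point that is blown up is replaced by a copy of $\PP^1_L$.
\end{proof}

\subsection{A lemma on valuations}

\begin{lemma}\label{lem:valuation}
Let $v$ be a valuation on a field $L$ whose value group $\Gamma$ is free of finite rank. Let $q_0$ be a form of degree $d$ over the valuation ring with $d$-anisotropic reduction. Let $\chi_0=1,\chi_1,\dots,\chi_l\in L^*$ be such that $v(\chi_i/\chi_j)$ is primitive in $\Gamma$ for $i\neq j$. Then $q_0(\mathbf y)+\sum_{i\geq1}\chi_iy_i^d$ is $d$-anisotropic.
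\end{lemma}

\begin{proof}
Suppose that there is a nontrivial zero over an extension of degree less than $d$. Extend $v$ to this field, with value group $\Gamma'$. Both $[\Gamma':\Gamma]$ and the residue degree are less than $d$. If $\mathbf y\neq0$, dividing by a coordinate of least value shows that $q_0(\mathbf y)\neq0$ and $v(q_0(\mathbf y))\in d\Gamma'$.

So the terms of the sum are not all zero, and two nonzero terms have the same value. Hence $v(\chi_i/\chi_j)\in d\Gamma'$ for some $i\neq j$. By primitivity, $\Gamma'/\Gamma$ contains an element of order $d$. This is a contradiction.
\end{proof}

\subsection{Numerical estimates}

\begin{lemma}\label{lem:numbers}
In the notation of Section 6,
\[
8gh\leq\binom g2,\qquad3s\leq n-k,\qquad3n\leq\binom g2^2,\qquad n^2\leq\binom g4^2.
\]
\end{lemma}

\begin{proof}
We have $g\geq790$ and $16g^2\leq n<16(g+1)^2$. Therefore
\[
16h\leq144+64\log_2(g+1)\leq g-1.
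\]
The last inequality holds at $g=790$, and its right side grows faster from there on. This gives the first estimate. Next,
\[
s\leq4g+g^2+12gh\leq2g^2\leq n/8,
\]
which gives the second because $n-k\geq n/2$. The other two follow from $\binom g2\geq7(g+1)$ and $\binom g4\geq16(g+1)^2$.
\end{proof}

\end{document}
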